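\documentclass[a4paper,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}{Remark}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\ent}{\operatorname{ent}}
\newcommand{\life}{\operatorname{life}}
\newcommand{\supp}{\operatorname{supp}}
\title{Slow entropy and the Bernoulli property for $[T,T^{-1}]$ systems with unipotent fibers}
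\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We study the skew product $S\rtimes_\tau T$ in which a centered random walk drives an ergodic unipotent translation $T$ of a compact quotient of a semisimple Lie group. All these systems are $K$-automorphisms, and we determine which ones are Bernoulli.

We prove that the $[T,T^{-1}]$ system of a horocycle map is Bernoulli. More generally, $S\rtimes_\tau T$ is Bernoulli when the polynomial slow entropy of $T$ takes its least possible value $3$. In every other case it is not even loosely Bernoulli. The positive result rests on a coupling under which one random walk of length $N$ follows, at a positive proportion of times, a copy of another that has been stretched by a factor $1+O(1/\log N)$.
\end{abstract}
\maketitle

\section{Introduction}
Fix a finite set $\A\subset\Z$ which generates the group $\Z$, and a probability vector $p$ on $\A$ with positive entries and mean zero. Let $S$ be the shift on $Y=\A^\Z$, endowed with the measure $\nu=p^{\Z}$, and put $\tau(y)=y(0)$. Each invertible measure preserving system $(X,\mu,T)$ then gives a transformation
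\[S\rtimes_\tau T\colon (y,x)\mapsto (Sy,T^{\tau(y)}x)\]
of $(Y\times X,\nu\times\mu)$, under which $x$ performs a random walk along its $T$-orbit. For $\A=\{-1,1\}$ this is the $[T,T^{-1}]$ system with fiber $T$. The skew product is a $K$-automorphism whenever $T$ is totally ergodic \cite{Mei}. The problem of deciding when it is Bernoulli goes back to the early days of Ornstein theory \cite{Wei}.

The answer is known at two extremes. Kalikow \cite{Kal} proved that the $[T,T^{-1}]$ system of a Bernoulli shift is not loosely Bernoulli. This holds for all fibers of positive entropy \cite{Rud88}, and Austin \cite{Aus} showed that the entropy of the fiber is even an isomorphism invariant. On the other side, the skew product is Bernoulli when $T$ is an irrational rotation \cite{AS}, as is every weakly mixing isometric extension of a Bernoulli shift \cite{Rud78}. Burton and Shields \cite{BS} constructed a mixing $T$ whose $[T,T^{-1}]$ system is Bernoulli. Dong and Kanigowski \cite{DK}, working with centered cocycles over hyperbolic maps, obtained the Bernoulli property for a class of fibers with slow orbit growth, which includes typical translation flows.

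Between these extremes lie the fibers whose orbits separate polynomially, the model being the horocycle flow. Fibers of this kind give non-Bernoulli $K$-automorphisms in the works of Katok \cite{Kat} and of Kanigowski, Rodriguez Hertz and Vinhage \cite{KRV}. Those arguments need a cocycle with nonzero mean, and they leave the centered case open.

\begin{question}\label{question}
Let $T$ be the time one map of the horocycle flow of a compact hyperbolic surface, or more generally a unipotent translation of a compact quotient of a semisimple group. Is $S\rtimes_\tau T$ Bernoulli?
\end{question}

As far as we know, this had not been decided for any ergodic fiber in this class. We decide it for all of them.

\subsection{Results}
Let $G$ be a connected semisimple linear Lie group with Lie algebra $\fg$, let $\Gamma$ be a cocompact lattice, and let $\mu$ be the Haar probability measure on $X=\Gamma\backslash G$. A \emph{unipotent translation} is a map $T(x)=x\exp(U)$, where $U\in\fg$ is nonzero and $\operatorname{ad}U$ is nilpotent. We write $\ent(T)$ for its topological slow entropy at the scale $n^t$. This is the exponent of polynomial growth of the number of $n$-Bowen balls needed to cover $X$. By a formula of Kanigowski, Vinhage and Wei \cite{KVW19}, recalled in Section~\ref{sec:unipotent}, one always has $\ent(T)\geq3$. Equality holds exactly when $U$ lies in an ideal of $\fg$ isomorphic to $\mathfrak{sl}_2(\R)$.

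\begin{theorem}\label{thm:bernoulli}
Let $T$ be an ergodic unipotent translation with $\ent(T)=3$. Then $S\rtimes_\tau T$ is Bernoulli. In particular, the $[T,T^{-1}]$ system of the horocycle map of a compact hyperbolic surface is Bernoulli.
\end{theorem}

\begin{theorem}\label{thm:notLB}
Let $T$ be an ergodic unipotent translation with $\ent(T)>3$. Then $S\rtimes_\tau T$ is a $K$-automorphism which is not loosely Bernoulli.
\end{theorem}

Thus the slow entropy of the fiber decides the matter.

\begin{corollary}\label{corollary}
For an ergodic unipotent translation $T$ the following are equivalent: $S\rtimes_\tau T$ is isomorphic to $S$; it is loosely Bernoulli; $\ent(T)=3$.
\end{corollary}

Indeed, $T$ has zero entropy, so $S\rtimes_\tau T$ and $S$ have the same entropy and Ornstein's isomorphism theorem applies.

Our setting also appears in the work of Carrasco-Vargas \cite{CV} on the topological classification of skew products. Its main idea is to describe an orbit segment of $S\rtimes_\tau T$ by a word of the base together with a Bowen ball of the fiber, indexed by the sites that the word visits. The slow entropy of the fiber then becomes visible on a scale determined by the walk. In \cite[Section 5]{CV} this is used to recover $\ent(T)$ from the topological conjugacy class of the $[T,T^{-1}]$ system of a unipotent translation. The Bernoulli property is not considered there.

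We too consider the fiber along the visited sites, for a pair of coupled walks. A coupling may stretch the set of visited sites slightly, so we need to know how much stretching the walk tolerates. We show that in time $N$ it tolerates a factor $1+\kappa/\log N$, for a small constant $\kappa$. When $\ent(T)=3$ this is enough, by the margin of the divergence of $\sum 1/(k\log k)$. When $\ent(T)>3$, long matched pieces of orbits are polynomially rare even if stretching is allowed.

Several other tools are borrowed. Matching horocycles by a M\"obius change of time is due to Ratner \cite{Ra78}. Improving a coupling scale by scale is a classical method in Ornstein theory, see \cite{Rud78,ORW}. Proposition~\ref{prop:filling} is a form of Marton's coupling argument \cite{Mar}, and coupling walks by successive midpoints is the scheme of Koml\'os, Major and Tusn\'ady \cite{KMT}. The proof of Theorem~\ref{thm:notLB} adapts to random walks the strategy of Ratner \cite{Ra79} and of Kanigowski, Vinhage and Wei \cite{KVW21}. The latter authors showed that the flow $\exp(sU)$ is itself loosely Bernoulli exactly when $\ent(T)=3$.

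\section{Preliminaries}
\subsection{Bernoulli and loosely Bernoulli systems}\label{sec:vwb}
For two words of length $n$, $\bar d$ is the proportion of positions at which they differ, and $\bar f$ is $1-j/n$, where $j$ is the length of a longest common subsequence. The same symbols denote the associated transportation distances between probability measures on words.

A finite partition is \emph{very weak Bernoulli} if for every $\epsilon>0$ there is $n$ with the following property: the expected $\bar d$ distance between the law of the name over $[0,n)$ and its conditional law given the name over $(-\infty,0)$ is less than $\epsilon$. A system whose $\sigma$-algebra is generated by an increasing sequence of such partitions is Bernoulli \cite{Orn}. A system is \emph{loosely Bernoulli} if every finite partition satisfies the same condition with $\bar f$ in place of $\bar d$ \cite{Fel,ORW}. This property holds for Bernoulli systems and passes to factors.

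Write $Z_n=y(0)+\dots+y(n-1)$. Given a finite partition $\xi$ of $X$, let $\widehat\xi$ be the partition of $Y\times X$ according to $(y(0),\xi(x))$. For fixed $x$, let $\mathcal L_n(x)$ be the law of the word
\[\big(y(i),\xi(T^{Z_i}x)\big)_{0\leq i<n}.\]
This is the conditional law of the $\widehat\xi$-name over $[0,n)$ given $x$ and $(y(i))_{i<0}$.

\subsection{The random walk}
Let $\sigma^2$ be the variance of $p$, and let $q$ be the greatest common divisor of $\A-\A$. Then $Z_n$ takes values in a single coset $\Lambda_n$ of $q\Z$. Put $p_n(z)=\PP(Z_n=z)$. The local limit theorem \cite[Chapter VII]{Pet} gives
\begin{equation}\label{llt}
p_n(z)=\frac{q}{\sigma\sqrt{2\pi n}}\,e^{-z^2/(2\sigma^2n)}+O(1/n)\quad\text{uniformly in }z\in\Lambda_n.
\end{equation}
In particular $p_n\leq C_0/\sqrt n$ for a constant $C_0$. For $0<\lambda\leq1/2$ and $p_n(z)>0$ define
\[f_n^\lambda(z)=\min\Big\{1,\ \max\Big\{\Big|\log\frac{p_n(z')}{p_n(z)}\Big| : z'\in\Lambda_n,\ |z'-z|\leq\lambda|z|+q\Big\}\Big\}.\]

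\begin{proposition}\label{prop:ratio}
There are $C_1,b_0>0$, depending only on $p$, such that $\E f_n^\lambda(Z_n)\leq C_1(\lambda+n^{-b_0})$.
\end{proposition}
\begin{proof}
We may assume that $n$ is large. Suppose that $|z|\leq\frac\sigma4\sqrt{n\log n}$. Then each $z'$ in the definition satisfies $|z'|\leq\frac\sigma2\sqrt{n\log n}$. At both points the exponential in \eqref{llt} is at least $n^{-1/8}$, so the relative error in \eqref{llt} is $O(n^{-3/8})$. Since $|z'^2-z^2|\leq3\lambda z^2+O(|z|+1)$, we get $f_n^\lambda(z)=O(\lambda z^2/n+n^{-3/8})$. Finally $\E Z_n^2=\sigma^2n$, and by Hoeffding's inequality the excluded values of $z$ have probability $O(n^{-b_0})$ for some $b_0\in(0,3/8)$.
\end{proof}

\subsection{Unipotent translations}\label{sec:unipotent}
Fix a Euclidean norm on $\fg$ and the corresponding left invariant metric on $G$. The quotient metric on $X$ satisfies $d(x,xg)\leq d(1,g)$. Put
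\[u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad v_c=\begin{pmatrix}1&0\\c&1\end{pmatrix},\qquad a_R=\begin{pmatrix}R^{1/2}&0\\0&R^{-1/2}\end{pmatrix}.\]
By the Jacobson--Morozov theorem and the linearity of $G$, there is a homomorphism $\SL_2(\R)\to G$ sending $u_s$ to $\exp(sU)$. We use the same letter for a matrix and its image. We have $a_Ru_sa_R^{-1}=u_{Rs}$, $a_Rv_ca_R^{-1}=v_{c/R}$, and
\begin{equation}\label{mobius}
u_{-s}\,v_c\,u_{s/(1-cs)}=\begin{pmatrix}1-cs&0\\c&(1-cs)^{-1}\end{pmatrix}.
\end{equation}
Let $\fs\subset\fg$ be the image of $\mathfrak{sl}_2(\R)$. As an $\fs$-module,
\[\fg=\fs\oplus\fz\oplus\fm,\]
where $\fz$ is the centralizer of $\fs$ and $\fm$ is a sum of nontrivial irreducible modules.

If the irreducible summands of $\fg$ have dimensions $j_i+1$, then $\ent(T)=\sum_i j_i(j_i+1)/2$. This is \cite[Theorem 1.10]{KVW19}; see \cite[Section 5]{CV} for the passage from the flow to its time one map. The summand $\fs$ contributes $3$. Hence
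\[\ent(T)=3\iff\fm=0\iff\fs\text{ is an ideal of }\fg.\]
Our proofs use the hypothesis on $\ent(T)$ in this algebraic form.

If $T$ is ergodic, then the constants are the only $\SL_2(\R)$-invariant functions in $L^2(X)$. So $T$ is mixing by the Howe--Moore theorem, and $S\rtimes_\tau T$ is a $K$-automorphism by \cite{Mei}.

\section{Stretchable fibers and proof of Theorem \ref{thm:bernoulli}}
\subsection{Sketch of the proof}
We first describe the argument informally. Given $x,x'\in X$, we want to couple two walks $Z,Z'$ so that $T^{Z_t}x$ and $T^{Z'_t}x'$ are close at most times. In time $N$ each walk visits about $R=\sqrt N$ sites. Any two horocycles of length $R$ contain arcs of length $\delta R$ which shadow each other, once one of them is stretched by a factor $1+O(\delta)$.

We make $Z'$ follow the stretched copy of $Z$ by coupling midpoints of dyadic time intervals. Each of the $\log_2 N$ dyadic levels fails with probability about $\delta$, so we can afford $\delta\approx1/\log N$. The walk spends a proportion about $\delta$ of its time in the arc, and on a fixed part of that time the two orbits are matched.

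During the remaining time we use the best coupling available for the shorter length $N/(\log N)^7$. This is compatible with the large scale constraints, because they carry little information. So the proportion of errors drops by about $1/\log N$ while $\log N$ grows by about $\log\log N$. These gains have a divergent sum, and therefore the proportion of errors cannot have a positive limit.

\subsection{The property of being stretchable}
The next definition isolates what we need from the fiber.

\begin{definition}\label{def:stretch}
A homeomorphism $T$ of a compact metric space $X$ is \textbf{stretchable} if for all $\epsilon>0$ and all integers $q\geq1$ there is $C\geq1$ with the following property. For every $M\in\N$ there is $\delta_0>0$ such that, whenever $0<\delta\leq\delta_0$, $R\geq\delta^{-3}$ and $x,x'\in X$, there are a nondecreasing function $\psi\colon\Z\to q\Z$ and a set $B\subset\Z\cap[-CR,CR]$ satisfying:
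\begin{enumerate}
\item $|\psi|\leq CR$, and $\psi(j)-\psi(i)\leq C\delta(j-i)+q$ for all $i\leq j$.
\item $B$ has diameter at most $\delta R$, and it has at least $\delta R/C$ elements in each coset of $q\Z$.
\item If $b\in B$ and $|j-b|\leq M$, then $\psi(j)=\psi(b)$ and $d(T^jx,T^{j+\psi(b)}x')\leq\epsilon$.
\end{enumerate}
\end{definition}

The last inequality says that $x$ and $T^{\psi(b)}x'$ are $\epsilon$-close in the Bowen metric indexed by $b+\{-M,\dots,M\}$. Theorem~\ref{thm:bernoulli} follows from the next two results.

\begin{theorem}\label{thm:criterion}
If $T$ is stretchable and $\mu$ is a $T$-invariant Borel probability measure, then $S\rtimes_\tau T$ is Bernoulli.
\end{theorem}

\begin{proposition}\label{prop:stretch}
An ergodic unipotent translation with $\fm=0$ is stretchable.
\end{proposition}
\begin{proof}
We first check the well-known fact that every orbit of the flow $(u_s)$ is dense. Let $O\subset X$ be open and nonempty. Choose a nonempty open set $O'$ and a neighborhood $\mathcal N$ of $1$ with $O'\mathcal N\subset O$. As $\fm=0$, for small $\epsilon'$ the products
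\[v_ca_\lambda u_\beta\exp(z),\qquad z\in\fz,\quad |c|,|\lambda-1|,|\beta|,\|z\|<\epsilon',\]
form a neighborhood $\mathcal N'$ of $1$. The measures of the sets $\bar x(\mathcal N')^{-1}$, $\bar x\in X$, are bounded below. By ergodicity, for large $R$ the set $X'=\bigcup_{0\leq s\leq R}O'u_{-s}$ has measure so close to $1$ that $X'a_R$ meets all of these sets.

Given $x\in X$, we can therefore find $x_1\in X'$ with $xa_R\in x_1a_R\mathcal N'$. That is, $x=x_1v_{c/R}a_\lambda u_{R\beta}\exp(z)$. Take $s\in[0,R]$ with $x_1u_s\in O'$, and put $s'=s/(1-cs/R)$. The orbit of $x$ contains the point
\[x_1v_{c/R}u_{s'}a_\lambda\exp(z)=x_1u_s\,(u_{-s}v_{c/R}u_{s'})\,a_\lambda\exp(z).\]
By \eqref{mobius} this point lies in $O'\mathcal N$, provided that $\epsilon'$ is small in terms of $\mathcal N$. This proves density.

Now fix $\epsilon$ and $q$. Let $W$ be the set of products $u_\alpha v_cu_{-\beta}\exp(z)$ with $|\alpha|,|\beta|<1$, $1<c<2$, and $z$ in a small open ball about $0$ in $\fz$ on which $d(1,\exp z)\leq\epsilon/3$. The set $W$ is open in $G$. By density, the open sets $\{(\bar x,\bar x'):\bar x'u_t\in\bar xW\}$, $t\in\R$, cover $X\times X$. By compactness, those with $|t|\leq t_0$ suffice, for some $t_0=t_0(\epsilon)$. We apply this to $(xa_R,x'a_R)$ and multiply on the right by $u_\beta a_R^{-1}$. The result is
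\begin{equation}\label{tangency}
x'u_{s_0'}=xu_{s_0}v_{c/R}\exp(z),\qquad |s_0|,|s_0'|\leq(t_0+1)R,\quad 1<c<2.
\end{equation}

Put $r=\delta R$. In the rest of the proof $\delta$ is small in terms of $\epsilon,q,M$, and we use that $\delta r\geq1/\delta$. Define
\[\phi(s_0+s)=s_0'-s_0+\frac{s}{1-cs/R}-s,\qquad 0\leq s\leq2r,\]
and extend $\phi$ continuously to $\R$ by a constant on each side. On $[s_0,s_0+2r]$ its derivative is $(1-cs/R)^{-2}-1$. This lies in $[0,10\delta]$, and it is at least $2\delta$ when $s\geq r$. By \eqref{mobius} and \eqref{tangency},
\begin{equation}\label{shadow}
d(xu_j,\,x'u_{j+\phi(j)})\leq2\epsilon/3,\qquad s_0\leq j\leq s_0+2r.
\end{equation}
Choose $\theta\in(0,1/3)$, depending only on $\epsilon$, with $d(1,u_s)\leq\epsilon/3$ for $|s|\leq3\theta$. Let $\psi=q\lfloor\phi/q\rfloor$ and
\[B=\{b\in\Z\cap[s_0+r,s_0+3r/2] : \theta\leq\phi(b)-\psi(b)\leq2\theta\}.\]
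Condition (1) and the inclusion $B\subset[-CR,CR]$ hold once $C$ is large in terms of $t_0$.

The image of $[s_0+r,s_0+3r/2]$ under $\phi$ has length at least $\delta r$, so it contains at least $\delta r/(2q)$ of the intervals $qi+[\theta,2\theta]$, $i\in\Z$. The preimage of each one has length at least $\theta/(10\delta)$, so it contains at least $\theta/(20q\delta)$ elements of each coset of $q\Z$. This gives (2) for $C\geq40q^2/\theta$.

Finally let $b\in B$ and $|j-b|\leq M$. As $M\leq r/2$ and $10\delta M\leq\theta$, we have $j\in[s_0,s_0+2r]$ and $0\leq\phi(j)-\psi(b)\leq3\theta<1$. Thus $\psi(j)=\psi(b)$, and (3) follows from \eqref{shadow}.
\end{proof}

\subsection{The cost of a coupling}
In the rest of this section we prove Theorem~\ref{thm:criterion}. Fix a stretchable $T$ and $\epsilon>0$, and let $C$ be given by Definition~\ref{def:stretch} for this $\epsilon$ and for the span $q$ of the walk. All lengths of words will be powers of $2$.

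Let $x,x'\in X$, and let $w,w'\in\A^n$ have partial sums $Z_i,Z_i'$. The \emph{cost} of $(w,w')$ from $(x,x')$ is
\[\frac1n\big|\{0\leq i<n : w_i\neq w_i'\ \text{ or }\ d(T^{Z_i}x,T^{Z_i'}x')>\epsilon\}\big|.\]
Let $D_n(x,x')$ be the least expected cost of a coupling of $p^{\otimes n}$ with itself, and let $D_n=\sup_{x,x'}D_n(x,x')$. Using an optimal coupling on each half in turn shows that $D_{2n}\leq D_n$. Our goal is to prove that $D_\infty=\lim_kD_{2^k}$ is zero.

A \emph{bridge} of length $n$ and sum $z$ is a word with law $p^{\otimes n}$ conditioned on $Z_n=z$. Let $V_n(x,x';z,z')$ be the least expected cost from $(x,x')$ of a coupling of two bridges with sums $z$ and $z'$. For $\ell\leq n$ put
\[\beta_{\ell,n}(z)=\Big(\frac{\ell}{2n}\log\frac1{p_n(z)}\Big)^{1/2},\qquad\bar\beta_{\ell,n}=\Big(\frac{\ell}{2n}\log|\supp p_n|\Big)^{1/2}.\]
Note that $|\supp p_n|=O(n)$, and that $\E\beta_{\ell,n}(Z_n)\leq\bar\beta_{\ell,n}$ by Jensen's inequality.

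\begin{proposition}\label{prop:filling}
Let $\ell\leq m\leq n$.
\begin{enumerate}
\item $V_n(x,x';z,z')\leq D_\ell+\beta_{\ell,n}(z)+\beta_{\ell,n}(z')$.
\item If $z_1,\dots,z_{n/m}$ are the sums of the consecutive blocks of length $m$ in a bridge of length $n$ and sum $z$, then
\[\frac mn\sum_i\E\beta_{\ell,m}(z_i)\leq\bar\beta_{\ell,m}+\beta_{\ell,n}(z).\]
\end{enumerate}
\end{proposition}
\begin{proof}
Cut the first bridge into blocks of length $\ell$, and let $\pi_i$ be the conditional law of the $i$-th block given the earlier ones. By the chain rule, the expected relative entropies of the $\pi_i$ with respect to $p^{\otimes\ell}$ add up to $\log(1/p_n(z))$. The inequalities of Pinsker and Jensen give
\[\frac\ell n\sum_i\E\|\pi_i-p^{\otimes\ell}\|_{TV}\leq\beta_{\ell,n}(z).\]
Define $\pi_i'$ in the same way for the second bridge. We couple the blocks from left to right. At step $i$ we take an optimal coupling of $p^{\otimes\ell}$ with itself from the two points of $X$ reached so far. We then alter the two blocks so that their laws become $\pi_i$ and $\pi_i'$. This can be done with probability of alteration at most $\|\pi_i-p^{\otimes\ell}\|_{TV}+\|\pi'_i-p^{\otimes\ell}\|_{TV}$. Averaging over $i$ proves (1).

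The law of $(z_1,\dots,z_{n/m})$ equals $\prod_ip_m(z_i)/p_n(z)$ on its support, and its entropy is at most $\frac nm\log|\supp p_m|$. That is,
\[\frac mn\sum_i\E\log\frac1{p_m(z_i)}\leq\log|\supp p_m|+\frac mn\log\frac1{p_n(z)}.\]
Part (2) follows from the concavity and subadditivity of the square root.
\end{proof}

\subsection{The dyadic coupling}
Let $\kappa>0$ be a small constant and let $m$ be a power of $2$, both to be chosen. For a large integer $k$ we use the scales
\begin{equation}\label{scales}
N=2^k,\quad R=\sqrt N,\quad\delta=\kappa/k,\quad r=\delta R,\quad n=2^{k-\lceil3\log_2k\rceil},\quad\ell=2^{k-\lceil7\log_2k\rceil}.
\end{equation}
Fix $x,x'\in X$. Take $\psi$ and $B$ from Definition~\ref{def:stretch} with $M=m\max_{a\in\A}|a|$. The map $F(j)=j+\psi(j)$ is injective, it preserves each coset of $q\Z$, and
\begin{equation}\label{distortion}
|F(j)-F(i)-(j-i)|\leq C\delta|j-i|+q.
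\end{equation}

Let $\pi,\pi'$ be probability measures on $\Z$ and let $z$ have law $\pi$. With probability $\min\{1,\pi'(F(z))/\pi(z)\}$ put $z'=F(z)$. Otherwise draw $z'$ from the normalization of $\pi'-\min\{\pi',F_*\pi\}$. Since $F$ is injective, $z'$ has law $\pi'$. We call this operation \emph{transferring $z$ from $\pi$ to $\pi'$}. Every transfer below uses fresh independent randomness.

Sample the walk $Z$. We define $Z'_t$ for $t=0$ and for $t\in[N,2N]\cap m\Z$ as follows.
\begin{itemize}
\item Put $Z_0'=0$, and obtain $Z_N'$ by transferring $Z_N$ from $p_N$ to $p_N$.
\item Obtain $Z'_{2N}$ by transferring $Z_{2N}$ from $p_N(\cdot-Z_N)$ to $p_N(\cdot-Z_N')$.
\item For $L=N/2,N/4,\dots,m$ in turn, consider each dyadic interval $[t,t+2L]\subset[N,2N]$. Obtain $Z'_{t+L}$ by transferring $Z_{t+L}$ from
\begin{equation}\label{midpoint}
\pi(j)=\frac{p_L(j-Z_t)\,p_L(Z_{t+2L}-j)}{p_{2L}(Z_{t+2L}-Z_t)}
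\end{equation}
to the measure $\pi'$ given by the same formula with $Z'$ in place of $Z$.
\end{itemize}
Let $\F_L$ be generated by $Z_t,Z_t'$ for $t\in[N,2N]\cap L\Z$. These values of $Z'$ depend only on these values of $Z$ and on the auxiliary randomness. Hence, given $\F_{2L}$, the new midpoints of $Z$ are independent with laws $\pi$, and those of $Z'$ are independent with laws $\pi'$. By induction $Z'$ has the law of the walk at the times where it is defined. Moreover, given $\F_L$, each of $Z,Z'$ is distributed at those times in $[N,2N]$ as a concatenation of independent bridges of length $L$.

Call a time $t$ \emph{matched} if $Z'_t=F(Z_t)$. For dyadic intervals $J\subset I\subset[N,2N]$ of lengths $m$ and $n$, define the events
\[E_I=\{\operatorname{dist}(Z_{\min I},B)\leq r\},\qquad H_J=\{Z_{\min J}\in B\text{ and both endpoints of $J$ are matched}\}.\]

\begin{proposition}\label{prop:dyadic}
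There are $\kappa,c_2>0$ and $m_0$, depending only on $p$ and $C$, with the following property. For each $m\geq m_0$ and all large $k$, uniformly in $x,x',I,J$,
\[\PP(E_I)\leq4C_0\delta,\qquad\PP(E_I\cap H_J)\geq c_2\delta.\]
\end{proposition}
\begin{proof}
At most $3r+1$ integers lie within distance $r$ of $B$, and $\min I\geq N$. This gives the first inequality.

Put $t=\min J$ and $B_t=B\cap\Lambda_t$. By \eqref{llt} there is $c_1>0$ such that, for large $k$, we have $p_N(z)\geq2c_1/R$ for all $z\in\Lambda_N$ with $|z|\leq(2C+2\sigma)R$. The increment $\Delta=Z_t-Z_N$ is independent of $(Z_N,Z_N')$, and $|\Delta|\leq2\sigma R$ with probability at least $3/4$. For such a value of $\Delta$ and for $b\in B_t$, the point $z=b-\Delta$ satisfies
\[\PP(Z_N=z,\ N\text{ is matched})\geq\min\{p_N(z),p_N(F(z))\}\geq2c_1/R.\]
Summing over $b$ we obtain
\begin{equation}\label{lower}
\PP(Z_t\in B,\ N\text{ is matched})\geq c_1|B_t|/R.
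\end{equation}

We now bound the probability that something fails afterwards. For a dyadic interval $P=[i,i+L]$ write $f(P)=f_L^{C\delta}(Z_{i+L}-Z_i)$. Condition on the whole walk $Z$ and on the earlier transfers. If $N$ is matched, then by \eqref{distortion} and the inequality $1-e^{-a}\leq a$, the time $2N$ is unmatched with probability at most $f([N,2N])$. Likewise, suppose that both endpoints of $P$ are matched, and let $P^-,P^+$ be its halves. Comparing the three factors in \eqref{midpoint} shows that the midpoint of $P$ is unmatched with probability at most $f(P)+f(P^-)+f(P^+)$. Put
\[Q=\mathbf 1_{\{|Z_t-Z_{\min I}|>r\}}+f([N,2N])+\sum_P\big(f(P)+f(P^-)+f(P^+)\big),\]
where $P$ runs over the dyadic intervals with $J\subsetneq P\subset[N,2N]$. By considering the first failure along this chain of intervals, we get
\[\PP\big(Z_t\in B,\ N\text{ is matched, and }E_I\cap H_J\text{ fails}\big)\leq\E\big[Q\,\mathbf 1_{\{Z_t\in B\}}\big].\]
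The variable $Q$ depends only on the steps taken after time $N$, and $Z_N$ is independent of those steps. So the right side is at most $C_0|B_t|R^{-1}\,\E Q$.

There are at most $4k$ terms $f(\cdot)$ in $Q$, and each dyadic length $L\geq m$ occurs in at most three of them. Proposition~\ref{prop:ratio} and Chebyshev's inequality give
\[\E Q\leq\frac{\sigma^2n}{r^2}+4C_1C\kappa+\frac{3C_1m^{-b_0}}{1-2^{-b_0}}.\]
Here $n/r^2\leq1/(\kappa^2k)$. We can thus choose $\kappa$ and $m_0$ so that $\E Q\leq c_1/(2C_0)$ for $m\geq m_0$ and large $k$. Together with \eqref{lower} this yields $\PP(E_I\cap H_J)\geq c_1|B_t|/(2R)\geq c_1\delta/(2C)$.
\end{proof}

\subsection{The Bernoulli property of $S\rtimes_\tau T$}
\begin{proposition}\label{prop:zero}
$D_\infty=0$.
\end{proposition}
\begin{proof}
Suppose that $D_\infty>0$, and put $\eta=c_2D_\infty/(8C_0)$. Choose first $\ell_0$ and then $m\geq\max\{\ell_0,m_0\}$ so that
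\begin{equation}\label{choice}
D_{\ell_0}+2\bar\beta_{\ell_0,m}\leq D_\infty+\eta.
\end{equation}
Let $k$ be large, so that in particular $\ell\geq m$. Fix $x,x'$ and consider the dyadic coupling. For an interval $P=[t,t+L]$ let $z_P,z_P'$ be the increments of $Z,Z'$ over $P$, and write
\[V(P)=V_L(T^{Z_t}x,T^{Z_t'}x';z_P,z_P').\]
One way to couple two walks, or two bridges, is to couple their values at the middle and at the end, and then use optimal couplings of bridges on each half. Therefore
\begin{equation}\label{split}
D_{2N}(x,x')\leq\tfrac12\E\big[V([0,N])+V([N,2N])\big],\qquad V(P)\leq\tfrac12\E\big[V(P^-)+V(P^+)\mid\F_L\big],
\end{equation}
the latter for every dyadic $P\subset[N,2N]$ of length $L>m$.

Let $I\subset[N,2N]$ be dyadic of length $n$, and put $\beta_I=\beta_{\ell,n}(z_I)+\beta_{\ell,n}(z_I')$. We bound $V(I)$ in two ways. First, Proposition~\ref{prop:filling}(1) gives
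\begin{equation}\label{first}
V(I)\leq D_\ell+\beta_I.
\end{equation}
Next let $J\subset I$ be dyadic of length $m$. On $H_J$, condition (3) of Definition~\ref{def:stretch} shows that $z_J=z_J'$, and that using the same bridge twice has cost zero. Thus $V(J)=0$ on $H_J$. Since $D_{\ell_0}\geq D_\infty$, in all cases
\[V(J)\leq D_{\ell_0}-D_\infty\mathbf 1_{H_J}+\beta_{\ell_0,m}(z_J)+\beta_{\ell_0,m}(z_J').\]
We iterate \eqref{split} from $I$ down to length $m$, and apply Proposition~\ref{prop:filling}(2) conditionally on $\F_n$. Using $\beta_{\ell_0,n}\leq\beta_{\ell,n}$, \eqref{choice} and $D_\infty\leq D_\ell$, we obtain
\begin{equation}\label{second}
V(I)\leq D_\ell+\beta_I+\eta-D_\infty\frac mn\sum_{J\subset I}\PP(H_J\mid\F_n).
\end{equation}
The event $E_I$ belongs to $\F_n$. Use \eqref{second} on $E_I$ and \eqref{first} on its complement. By Proposition~\ref{prop:dyadic},
\[\E V(I)\leq D_\ell+2\bar\beta_{\ell,n}+4C_0\delta\eta-c_2\delta D_\infty=D_\ell+2\bar\beta_{\ell,n}-\tfrac12c_2\delta D_\infty.\]
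By \eqref{split} the same bound holds for $\E V([N,2N])$. Also $\E V([0,N])\leq D_\ell+2\bar\beta_{\ell,N}$ by Proposition~\ref{prop:filling}(1). With the scales \eqref{scales}, both $\bar\beta_{\ell,n}$ and $\bar\beta_{\ell,N}$ are $O(k^{-3/2})$, whereas $\delta=\kappa/k$.

All these estimates are uniform in $x,x'$. Writing $d_k=D_{2^k}$, we have found $c>0$ such that
\[d_{k-\lceil7\log_2k\rceil}-d_{k+1}\geq c/k\quad\text{for all large }k.\]
For large $j$, the interval $[2^j,2^{j+1}]$ contains at least $2^j/(9j)$ nonoverlapping intervals of the form $[k-\lceil7\log_2k\rceil,k+1]$. As $(d_k)$ is nonincreasing, it follows that $d_{2^j}-d_{2^{j+1}}\geq c/(18j)$. The sum over $j$ diverges, which is impossible because $0\leq d_k\leq1$.
\end{proof}

It remains to pass from closeness in $X$ to closeness of names. We do this with partitions of null boundary, as in the argument of Katok used in \cite[Section 3]{CV}.

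\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Let $\xi$ be a finite Borel partition of $X$ whose atoms have boundaries of measure zero. Let $\partial_\epsilon\xi$ be the set of points lying within distance $\epsilon$ of an atom other than their own. Then $\mu(\partial_\epsilon\xi)\to0$ as $\epsilon\to0$. An optimal coupling for $D_n(x,x')$ shows that
\[\bar d(\mathcal L_n(x),\mathcal L_n(x'))\leq D_n+\frac1n\sum_{i<n}\PP(T^{Z_i}x\in\partial_\epsilon\xi).\]
Since $\mu$ is invariant, the integral of the right side with respect to $\mu\times\mu$ is $D_n+\mu(\partial_\epsilon\xi)$. By Proposition~\ref{prop:zero} this is as small as we wish, if we take $\epsilon$ small and then $n$ large.

The past $\widehat\xi$-name is a function of $x$ and $(y(i))_{i<0}$. By convexity of $\bar d$, it follows that $\widehat\xi$ is very weak Bernoulli. Now take an increasing sequence of such partitions $\xi$ with diameters tending to zero. The factors generated by the partitions $\widehat\xi$ are Bernoulli and increase to the whole system, which is therefore Bernoulli \cite{Orn}.
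\end{proof}

\section{Proof of Theorem \ref{thm:notLB}}
In this section $T$ is an ergodic unipotent translation with $\fm\neq0$. The $K$ property was noted in Section~\ref{sec:unipotent}. The center of $G$ is finite, and dividing by it produces a factor of $S\rtimes_\tau T$. So we may assume that the center is trivial, and we identify $G$ with the identity component of $\operatorname{Aut}(\fg)$. As $G$ preserves the Killing form, it is a closed semialgebraic subset of $\operatorname{End}(\fg)$, and $\|g^{-1}\|\leq C\|g\|$. From now on $A$ and $C$ denote constants that depend only on $G,\Gamma,U,p$ and may change from line to line.

We will use two standard facts.
\begin{itemize}
\item[(F1)] Let $\mathcal V$ be a finite dimensional normed space of real analytic maps from $G$ to a Euclidean space, and let $\Omega\subset G$ be compact. There is $\alpha>0$ such that the Haar measure of $\{g\in\Omega:\|f(g)\|\leq\theta\|f\|\}$ is $O(\theta^\alpha)$, uniformly in $f\in\mathcal V\setminus\{0\}$ and $\theta>0$.
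\item[(F2)] If a polynomial $P$ is positive on a closed semialgebraic subset of a Euclidean space, then $1/P$ has at most polynomial growth on that set.
\end{itemize}
Fact (F1) follows from \cite[Proposition 3.4]{KM}, applied to the coordinates of $f$ in finitely many charts, since the supremum over any ball is a norm on $\mathcal V$. Fact (F2) is a case of \cite[Proposition 2.6.2]{BCR}.

\subsection{The lifetime of a pair of nearby points}
Let $\omega$ span the line $\bigwedge^3\fs\subset\bigwedge^3\fg$, and let $G_\omega$ be its stabilizer. This group contains $\exp\fz$ and the image of $\SL_2(\R)$, and it normalizes $\fs$. If $w\in\fm$ normalizes $\fs$, then $[w,\fs]\subset\fs\cap\fm=0$, so $w=0$. Hence the map $w\mapsto\exp(w)\omega$ is injective near $0$ in $\fm$.

Write $\fg=\fg_1\oplus\fg_2$ as a sum of ideals, where $\fg_1$ is the smallest ideal containing $\fs$. Fix a compact set $\Omega$ with $\Gamma\Omega=G$. Since $\Gamma$ is discrete, there is $\rho>0$ such that the identity is the only $\gamma\in\Gamma$ with $\|(\gamma-1)|_{\fg_i}\|<\rho$ for both $i=1,2$. Fix a neighborhood $\mathcal O$ of $1$ in $G$ so small that
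\begin{equation}\label{small}
\|(og_1g_2^{-1}o^{-1}-1)|_{\fg_2}\|<\rho\qquad\text{for all }o\in\Omega,\ g_1,g_2\in\mathcal O,
\end{equation}
and so small that $g=\exp(w)\exp(z)h$ defines coordinates on $\mathcal O$. Here $w\in\fm$ and $z\in\fz$ are near $0$, and $h\in\SL_2(\R)$ is near the identity.

\begin{definition}
For $g\in\mathcal O$ put $\zeta(g)=w+hU-U\in\fm\oplus\fs$. The \textbf{lifetime} of $g$ is
\[\life(g)=\inf\{|s|:s\in\R,\ \|u_s\zeta(g)\|\geq1\}\in[0,\infty].\]
\end{definition}

Informally, this is the length over which the orbits of $x$ and $xg$ stay close when a change of time is allowed. Note that $\life(g)\to\infty$ as $g\to1$.

\begin{proposition}\label{prop:renormalize}
Let $g\in\mathcal O$ and $1\leq R\leq\life(g)$. Then
\[\hat g:=a_R^{-1}ga_R=\exp(\hat w)\exp(z)\hat h,\]
where $\hat w=a_R^{-1}w$ has norm at most $CR^{-1/2}$ and $\hat h=a_R^{-1}ha_R$ has norm at most $C$. In particular $\|\hat g\|\leq C$ and $\|\hat g\omega-\omega\|\leq CR^{-1/2}$.
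\end{proposition}
\begin{proof}
An irreducible summand of $\fg$ of dimension $j+1$ has a basis $e_0,\dots,e_j$ with $[U,e_0]=0$, $[U,e_i]=e_{i-1}$ and $a_Re_i=R^{j/2-i}e_i$. Let $\zeta_i$ be the corresponding coordinates of $\zeta(g)$. The $e_0$-coordinate of $u_s\zeta(g)$ is $\sum_i\zeta_is^i/i!$. This polynomial is bounded by $C$ on $[-R,R]$, so $|\zeta_i|\leq CR^{-i}$. The summands of $\fm$ have $j\geq1$, and the bound on $\hat w$ follows.

If $c$ is the lower left entry of $h$, then the lower left entry of $hU\in\fs$ is $-c^2$. The same estimate, with $i=j=2$, gives $|c|\leq C/R$. Passing from $h$ to $\hat h$ multiplies this entry by $R$ and enlarges no other entry.
\end{proof}

\subsection{Contacts are rare}
Let $\eta\in(0,1)$ be small, to be fixed in the next proof. An \emph{$R$-contact} of $(x,x')\in X\times X$ is a triple $(s,s',g)\in\Z\times\Z\times\mathcal O$ with
\[x'u_{s'}=xu_sg,\qquad|s|,|s'|\leq R^{1+\eta},\qquad\life(g)\geq R.\]

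\begin{proposition}\label{prop:contacts}
There is $\eta>0$ such that the following holds for all large $R$.
\begin{enumerate}
\item The set of pairs $(x,x')$ that have an $R$-contact has measure at most $CR^{-\eta}$.
\item There is $X_R\subset X$ with $\mu(X_R)\leq CR^{-\eta}$ such that, for $x\notin X_R$ and every $x'\in X$, at most $CR$ integers $s$ occur in $R$-contacts $(s,s',g)$ of $(x,x')$ with $\life(g)<2R$.
\end{enumerate}
\end{proposition}
\begin{proof}
A contact gives $x'a_R=xa_Rk$, where $k=u_{s/R}\,\hat g\,u_{-s'/R}$. The entries of $u_t$ are polynomials in $t$, and $u_t$ fixes $\omega$. So Proposition~\ref{prop:renormalize} gives
\begin{equation}\label{k}
\|k\|\leq CR^{A\eta},\qquad\|k\omega-\omega\|\leq CR^{A\eta-1/2}.
\end{equation}

By rounding $s/R$ and $s'/R$ we can also write $k=u_ik_0u_{-i'}$, with integers $|i|,|i'|\leq R^\eta$, $\|k_0\|\leq C$ and $\|k_0\omega-\omega\|\leq CR^{-1/2}$. The analytic map $k_0\mapsto k_0\omega-\omega$ is not identically zero, because $\fm\neq0$. By (F1) and the unimodularity of $G$, all the possible $k$ lie in a fixed set of Haar measure at most $CR^{2\eta-\alpha/2}$. Integrating first over $x'$ proves (1) for small $\eta$.

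For (2), let $\Sigma=\{\gamma\in G:\|(\gamma-1)|_{\fg_1}\|\geq\rho\}$ and define
\[f_\gamma(o)=o^{-1}\gamma o\,\omega-\omega,\qquad o\in G.\]
We claim that $f_\gamma\neq0$ for $\gamma\in\Sigma$. Otherwise the closed normal subgroup $\bigcap_o oG_\omega o^{-1}$ acts nontrivially on $\fg_1$. As $G$ has trivial center, this subgroup is a product of simple factors of $G$. So some simple ideal $\fg_0\subset\fg_1$ normalizes $\fs$. By the minimality of $\fg_1$ we have $0\neq[\f g_0,\fs]\subset\fg_0\cap\fs$. This intersection is an ideal of both simple algebras, so $\fs=\fg_0$. That contradicts $\fm\neq0$.

The maps $f_\gamma$ belong to a finite dimensional space of analytic maps. Choose finitely many points $o_i\in G$ such that $\|f\|^2=\sum_i\|f(o_i)\|^2$ defines a norm on this space. Then $\|f_\gamma\|^2$ is a polynomial in $\gamma$, positive on the closed semialgebraic set $\Sigma$. By (F2),
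\[\|f_\gamma\|\geq C^{-1}\|\gamma\|^{-A},\qquad\gamma\in\Sigma.\]
Also, distinct elements of $\Gamma$ of norm at most $M$ are at distance at least $1/(CM)$ in $\operatorname{End}(\fg)$, so there are at most $CM^A$ of them.

Consider two contacts $(s_i,s_i',g_i)$ of $(x,x')$, $i=1,2$, whose associated elements $k_1,k_2$ are different. Write $xa_R=\Gamma o$ with $o\in\Omega$. Then $\gamma=ok_1k_2^{-1}o^{-1}$ is a nontrivial element of $\Gamma$. Since $\SL_2(\R)$ acts trivially on $\fg_2$, the elements $k_i$ and $g_i$ agree on $\fg_2$. By \eqref{small} and the choice of $\rho$, it follows that $\gamma\in\Sigma$. Moreover, \eqref{k} gives
\[\|\gamma\|\leq CR^{A\eta},\qquad\|f_\gamma(o)\|\leq CR^{A\eta-1/2}.\]
Let $X_R$ be the set of points $\Gamma oa_R^{-1}$, $o\in\Omega$, for which some $\gamma\in\Gamma\cap\Sigma$ satisfies these two inequalities. By (F1) and the previous paragraph,
\[\mu(X_R)\leq CR^{A\eta}\,(R^{A\eta-1/2})^\alpha.\]
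Since $A$ and $\alpha$ do not depend on $\eta$, this is at most $CR^{-\eta}$ for small $\eta$.

Now let $x\notin X_R$. All contacts of $(x,x')$ have the same associated element $k$. For each of them we can write
\[k=\exp(u_{s/R}\hat w)\cdot l,\qquad l=\exp(z)\,u_{s/R}\hat hu_{-s'/R}\in G_\omega.\]
The vector $u_{s/R}\hat w\in\fm$ has norm at most $CR^{A\eta-1/2}$. For small $\eta$ and large $R$ it is therefore determined by $k\omega$. Hence $l$ is determined by $k$ as well. We have
\[u_{s/R}\hat w=a_R^{-1}u_sw,\qquad lU=R\,a_R^{-1}u_shU.\]
It follows that the vector $\zeta_*=u_s\zeta(g)$ is the same for all contacts of $(x,x')$. Consequently $\life(g)$ is the distance from $s$ to the set $\{t:\|u_{-t}\zeta_*\|\geq1\}$. If $R\leq\life(g)<2R$, then the polynomial $t\mapsto\|u_{-t}\zeta_*\|^2-1$ is nonconstant and has a root within distance $2R$ of $s$. Its degree is at most $2\dim\fg$, which proves (2).
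\end{proof}

\subsection{Counting matched pairs}
\begin{proof}[Proof of Theorem \ref{thm:notLB}]
Let $R_0$ be a large power of $2$. Choose a finite partition $\xi$ of $X$ of such small diameter that any two points of an atom have the form $x,xg$ with $g\in\mathcal O$ and $\life(g)\geq R_0$. As $T$ is ergodic with finite entropy, Krieger's theorem \cite{Kri} allows us to refine $\xi$ to a finite generator for $T$.

The backward walk visits every integer almost surely. So the past $\widehat\xi$-name determines $x$ and $(y(i))_{i<0}$, and the conditional law of the name over $[0,N)$ given the past is $\mathcal L_N(x)$. Suppose that $S\rtimes_\tau T$ is loosely Bernoulli. By the triangle inequality there is $N$ with
\[\iint\bar f(\mathcal L_N(x),\mathcal L_N(x'))\,d\mu(x)\,d\mu(x')<1/2.\]
We obtain random points $(y,x)$ and $(y',x')$, each with law $\nu\times\mu$, such that $x$ and $x'$ are independent. We also obtain a random set $\mathcal M\subset\{0,\dots,N-1\}^2$, the graph of a strictly increasing partial map, with
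\begin{equation}\label{many}
\E|\mathcal M|>N/2.
\end{equation}
For $(i,i')\in\mathcal M$ the points $x_i=T^{Z_i}x$ and $x'_{i'}=T^{Z'_{i'}}x'$ lie in the same atom of $\xi$. Thus $x'_{i'}=x_ig$ with $g\in\mathcal O$ and $\life(g)\geq R_0$. We fix such a $g$ and call $\life(g)$ the lifetime of the pair $(i,i')$. We count the pairs according to their lifetime.

Let $R_*$ be the least power of $2$ with $R_*\geq R_0$ and $R_*^{2+\eta}>N$. By Kolmogorov's inequality, both walks stay in $[-R_*^{1+\eta},R_*^{1+\eta}]$ up to time $N$, except with probability $CR_*^{-\eta}$. When they do, a pair of lifetime at least $R_*$ gives an $R_*$-contact of $(x,x')$. By Proposition~\ref{prop:contacts}(1), the expected number of pairs of lifetime at least $R_*$ is at most $CNR_*^{-\eta}$.

Next let $R$ be a power of $2$ with $R_0\leq R<R_*$. Put $L=\lceil R^{2+\eta}\rceil\leq N$, and cover $[0,N)$ by at most $2N/L$ consecutive blocks $[t,t+L)$. Let $n_t(s)$ be the number of times $i$ in the block with $Z_i-Z_t=s$. Call the block \emph{regular} for the first orbit if
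\[x_t\notin X_R,\qquad\max_{t\leq i<t+L}|Z_i-Z_t|\leq R^{1+\eta},\qquad\sum_sn_t(s)^2\leq L^{3/2}R^{\eta/4}.\]
Regular blocks for the second orbit are defined in the same way. The point $x_t$ has law $\mu$, and
\[\E\sum_sn_t(s)^2=\sum_{0\leq i,j<L}p_{|i-j|}(0)\leq CL^{3/2}.\]
Hence a block is irregular with probability at most $CR^{-\eta/4}$. The expected number of pairs of $\mathcal M$ with a coordinate in an irregular block is thus at most $CNR^{-\eta/4}$.

Since $\mathcal M$ is increasing, it meets at most $4N/L$ products $[t,t+L)\times[t',t'+L)$. Consider one whose two blocks are regular. A pair $(i,i')$ in it with lifetime in $[R,2R)$ gives an $R$-contact of $(x_t,x'_{t'})$ with $s=Z_i-Z_t$. By Proposition~\ref{prop:contacts}(2), at most $CR$ sites $s$ arise in this way. By the Cauchy--Schwarz inequality, the number of such pairs in this product is at most
\[\Big(CR\sum_sn_t(s)^2\Big)^{1/2}\leq CLR^{-\eta/8}.\]
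So the expected number of pairs of $\mathcal M$ with lifetime in $[R,2R)$ is at most $CNR^{-\eta/8}$.

Summing over $R$ gives $\E|\mathcal M|\leq CNR_0^{-\eta/8}$, where $C$ does not depend on $R_0$, $\xi$ or $N$. For large $R_0$ this contradicts \eqref{many}.
\end{proof}

\section{Examples}
\begin{example}[Horocycle maps]
Let $G=\operatorname{PSL}_2(\R)$ and $\A=\{-1,1\}$. For every cocompact lattice the horocycle map $T$ is ergodic and $\ent(T)=3$. By Corollary~\ref{corollary}, all the resulting $[T,T^{-1}]$ systems are isomorphic to the fair coin shift. In the topological category, by contrast, slow entropy on the scale constructed in \cite{CV} still detects the fiber.
\end{example}

\begin{example}[A relative square]
With $T$ as above, $T\times T$ is an ergodic unipotent translation with $\ent(T\times T)=6$. The system $S\rtimes_\tau(T\times T)$ is the relatively independent self-joining of $S\rtimes_\tau T$ over $S$. We obtain an explicit Bernoulli system with a factor of full entropy, over which its relative square is a $K$-automorphism that is not loosely Bernoulli.
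\end{example}

\begin{example}[Both behaviors on one space]
Let $\Gamma$ be an irreducible cocompact lattice in $\SL_2(\R)\times\SL_2(\R)$, and let $T_t$ be the translation by $(u_1,u_t)$. Each $T_t$ is ergodic by Moore's theorem. We have $\ent(T_0)=3$, and $\ent(T_t)=6$ for $t\neq0$. So $S\rtimes_\tau T_t$ is a continuous family of $K$-automorphisms of constant entropy which is Bernoulli at $t=0$ and is not loosely Bernoulli at any other parameter.
\end{example}

\begin{remark}
Two restrictions are used in the proof of Theorem~\ref{thm:bernoulli}. The compactness of $X$ makes Proposition~\ref{prop:stretch} uniform in the pair of points. The fact that the steps are independent integers gives the exact decomposition into bridges. We do not treat nonuniform lattices, or the real valued H\"older cocycles over hyperbolic maps considered in \cite{DK}.
\end{remark}

\end{document}
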